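\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Jac}{\operatorname{Jac}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Lawson surface is the only minimal surface of genus two in the three-sphere immersed by first eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed hyperelliptic minimal surface immersed in the round three-sphere by first eigenfunctions is a Lawson surface $\xi_{g,1}$. In genus two, Yau's first eigenvalue conjecture is therefore equivalent to the uniqueness of $\xi_{2,1}$. We deduce this from a characterization of all the Lawson surfaces which has no spectral hypothesis: they are the only closed embedded minimal surfaces whose quotient by a single rotation about a great circle is a sphere.
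\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and brief discussion of the results}

The surfaces $\xi_{m-1,k-1}$ constructed by Lawson \cite{Lawson} show that $\Sph^3$ contains closed embedded minimal surfaces of every genus. Such a surface is unique in genus zero, by Almgren \cite{Almgren}, and in genus one, by Brendle \cite{Brendle}. Uniqueness fails in genus three \cite{KPS}. In genus two the only known example is $\xi_{2,1}$, and whether there are others is a well-known open question.

The existing characterizations in genus at least two assume a large symmetry group. Kapouleas and Wiygul \cite{KW} characterized $\xi_{m-1,k-1}$ by its genus and a group of order $8km$, and Kusner, L\"u and Wang \cite{KLW} replaced this group by certain subgroups of small index. Espinar and P\'erez \cite{EP} characterized $\xi_{2,1}$ by its genus and a dihedral group of order eight.

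In genus one there is an older result of a different kind. The coordinate functions of a minimal surface in $\Sph^3$ are eigenfunctions of the Laplacian with eigenvalue $2$, and Yau conjectured \cite[Problem 100]{Yau} that for embedded surfaces this is the first nonzero eigenvalue $\lambda_1$. Montiel and Ros \cite{MR} proved in 1986 that the Clifford torus is the only minimal torus in $\Sph^3$ with $\lambda_1=2$.

In this article we prove the corresponding statement in genus two, assuming neither symmetry nor embeddedness. More generally, Theorem \ref{T:hyp} states that \emph{a closed hyperelliptic minimal surface of genus $g\ge2$ in $\Sph^3$ with $\lambda_1=2$ is congruent to $\xi_{g,1}$.} The uniqueness question in genus two is thereby reduced to Yau's conjecture, which we do not prove. Theorem \ref{T:hyp} follows from the unconditional Theorem \ref{T:rot}: \emph{a closed embedded minimal surface of genus $(m-1)(k-1)$, invariant under one rotation of order $k$ about a great circle which it meets in $2m$ points, is congruent to $\xi_{m-1,k-1}$.} For $\xi_{g,1}$ the group required has order two.

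The proof has two parts. In Section \ref{S:mirror} we show that the rotation forces a reflectional symmetry. Moving planes have no starting position here. Instead we slice the surface into arcs, using the two-piece property of Ros \cite{Ros}, and apply the maximum principle to the direction of certain secants of these arcs. This is a variant of the Alexandrov function of \cite{KKS}.

The surface is then generated by a free boundary minimal polygon in a wedge of angle $\pi/k$, and we prove that this polygon is unique by letting the angle tend to zero. In Section \ref{S:poly} we show that all such polygons are nondegenerate. The upper bound on the index uses the comparison of area and energy of Ejiri and Micallef \cite{EM}, and a matching lower bound comes from a flux function of the Gauss map. Section \ref{S:angle} gives openness and compactness. Section \ref{S:thin} treats small angles, where the polygons approach the saddle towers of Karcher \cite{Karcher}. Continuity methods have been used for related problems in $\R^3$ by Cos\'in and Ros \cite{CR}, Meeks and Wolf \cite{MW}, and P\'erez and Traizet \cite{PT}, whose classification of saddle towers is a Euclidean analogue of Theorem \ref{T:rot}. The angle serves as a deformation parameter for the Lawson surfaces in \cite{HHT}.

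\subsection*{Notation and conventions}

We write the points of $\Sph^3\subset\C^2$ as $X=(z,w)=(re^{i\theta},\rho e^{i\psi})$, and a dot denotes the real inner product. We set $C:=\{w=0\}$. The Killing fields $\partial_\psi$ and $\partial_\theta$ generate the rotations \emph{about} $C$ and \emph{along} $C$ respectively, and $\partial_r$ refers to the coordinates $(r,\theta,\psi)$.

Closed surfaces are connected. On a minimal surface $\nu=(\nu_z,\nu_w)$ is a unit normal, $A$ is the second fundamental form, $\eta$ is the outward conormal, and $L:=\Delta+|A|^2+2$. We set $J:=\nu\cdot\partial_\psi$. With the appropriate orientation we have
\begin{equation}\label{E:basic}
\Delta X=-2X,\quad \Delta\nu=-|A|^2\nu,\quad LJ=0,\quad \Jac z=J,\quad \Jac\nu_z=-\tfrac12|A|^2J .
\end{equation}
We write $|P|$ for the area of $P$ and $\Ecal(Y):=\frac12\int|\nabla Y|^2$.

\section{A rotation forces a mirror}\label{S:mirror}

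In this section $m,k\ge2$ and $S$ is a closed embedded minimal surface of genus $(m-1)(k-1)$. We assume that $S$ is invariant under $(z,w)\mapsto(z,e^{2\pi i/k}w)$ and meets $C$ in exactly $2m$ points, which we call \emph{vertices}. Since these fixed points are isolated, $S$ is orthogonal to $C$. By the Riemann--Hurwitz formula the quotient $\widehat S$ is a sphere. The functions $z$, $J$ and
$$\zeta:=\big(w/(1+r)\big)^k$$
descend to $\widehat S$. Note that $\zeta$ identifies the quotient of each closed hemisphere $\{\theta=\text{const}\}$ with the closed unit disc.

\subsection*{Slices}

\begin{lemma}[Slices]\label{L:slices}
The following hold.
\\(i) $\nu_w\ne0$ except at the vertices. Near a vertex $S$ is a graph $\theta=\theta_0+\Re(bw^k)+O(|w|^{k+1})$ with $b\neq0$.
\\(ii) $z$ has exactly two zeros $q_\pm$ on $\widehat S$, and $J\neq0$ there.
\\(iii) Each level set of $\theta$ in $\widehat S$ is an arc from $q_-$ to $q_+$, which we call a \emph{slice}. It is embedded by $\zeta$ as a regular $C^1$ arc which meets the unit circle only at its endpoints, and transversally.
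\end{lemma}

\begin{proof}
By \cite{Ros} every great sphere divides $S$ into exactly two components. Hence for $a\in\C\setminus\{0\}$ the nodal set of $a\cdot z$ divides $\widehat S$ into two components. This nodal set is a finite graph whose valences are even and positive. By Euler's formula a point of valence at least four would give at least three components. So the nodal set is a Jordan curve without singular points.

If $\nu=(a,0)$ at a point which is not a vertex, then that point is a singular zero of $a\cdot z$, which is impossible. At a vertex the leading term of $\theta-\theta_0$ is an invariant harmonic polynomial $\Re(bw^{jk})$. This gives valence $2j$ in $\widehat S$, so $j=1$ and (i) follows.

By (i), $\theta$ is a $C^1$ submersion away from the zeros of $z$, where we use $\zeta$ as a coordinate at the vertices. At a zero of $z$ we have $\nu_w\cdot w=0$, so $J\neq0$ and $dz$ is invertible. Each zero thus has index one for $\nabla\theta$, and (ii) follows from the Poincar\'e--Hopf theorem. Each nodal curve is cut by $q_\pm$ into two level sets of $\theta$. Together with the transversality in (i) and (ii), this gives (iii).
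\end{proof}

We orient the slices from $q_-$ to $q_+$ and regard them as disjoint, so that they foliate a compact cylinder. Their unit tangent in the $\zeta$-disc is continuous on this cylinder. On the boundary circle corresponding to $q_-$ it stays in a fixed open half-plane. It therefore equals $e^{i\vartheta}$ for a continuous real function $\vartheta$. The space of pairs $x\le y$ on a common slice retracts onto its diagonal, so there is a continuous real function $\alpha$ on it with
$$\alpha(x,y)\equiv\arg\big(\zeta(y)-\zeta(x)\big)\pmod{2\pi},\qquad \alpha(x,x)=\vartheta(x).$$

Away from the vertices, the derivative $|\zeta|'$ along the slices is $J$ times a continuous nonvanishing factor. We call its zeros \emph{folds}. By analyticity each slice has finitely many. On $U_\pm:=\{\pm|\zeta|'\geq0\}$, with the vertices removed, let $\phi_\pm$ be the determination of $\arg(\pm\zeta)$ in $[\vartheta-\pi/2,\vartheta+\pi/2]$. At a fold we have
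\begin{equation}\label{E:fold}
\phi_\pm=\vartheta\mp\pi/2\quad\text{if the slice runs counterclockwise},\qquad
\phi_\pm=\vartheta\pm\pi/2\quad\text{if it runs clockwise}.
\end{equation}

\subsection*{Chords}

\begin{definition}[Chords]
A \emph{chord} is a pair $x<y$ on a slice such that $|\zeta(x)|=|\zeta(y)|$ and $|\zeta|\le|\zeta(x)|$ between $x$ and $y$. We denote by $M$ the maximum of $\alpha$ on the closure of the set of chords.
\end{definition}

A pair in this closure is either a chord, or $(x,x)$ with $x$ a fold or a vertex.

\begin{lemma}[Properties of chords]\label{L:chords}
(i) For every chord, $|\alpha(x,y)-\phi_-(x)|<\pi/2$, $|\alpha(x,y)-\phi_+(y)|<\pi/2$, and $2\alpha(x,y)=\phi_-(x)+\phi_+(y)$.
\\(ii) $\phi_\pm\le M+\pi/2$ on $U_\pm$, and $\vartheta\le M$ at every fold.
\end{lemma}

\begin{proof}
For $x<t\le y$ the vector $\zeta(t)-\zeta(x)$ has positive inner product with $-\zeta(x)$. The first inequality follows by continuity in $t$, and the second is similar. The equality then follows from $\zeta(y)-\zeta(x)=|\zeta(x)|(e^{i\phi_+(y)}+e^{i\phi_-(x)})$.

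Every point with $|\zeta|'<0$ begins a chord, and every point with $|\zeta|'>0$ ends one. By the maximum principle $J$ takes both signs near each of its zeros, so such points are dense in $U_-$ and $U_+$ respectively. Now (ii) follows from (i) and \eqref{E:fold}.
\end{proof}

\begin{theorem}[The mirror]\label{T:mirror}
After a rotation about $C$, the surface $S$ is invariant under $w\mapsto\overline w$. Moreover $P:=S\cap\{0\le\psi\le\pi/k\}$ is a disc, and in its interior $J$ has no zeros and $z$ has exactly one.
\end{theorem}

\begin{proof}
Let $\alpha(x,y)=M$, with $(x,y)$ in the closure of the set of chords. We first show that $S$ is invariant under a reflection $\psi\mapsto\text{const}-\psi$ which exchanges $x$ and $y$ and reverses their slice. By analyticity it is enough to do this locally. There are three cases.

\emph{Case 1: $x\ne y$.} Let $c:=|\zeta(x)|$. Suppose that $|\zeta(x')|=c$ for some $x<x'<y$. Then $x'$ is a fold, and $(x,x')$ and $(x',y)$ are chords. If $x'$ is counterclockwise, then $\phi_-(x)<\phi_+(x')+\pi=\phi_-(x')$, so $\alpha(x',y)>M$. If it is clockwise, then similarly $\alpha(x,x')>M$. Hence $|\zeta|<c$ strictly between $x$ and $y$.

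If $y$ were a counterclockwise fold, we would have $M<\phi_+(y)+\pi/2=\vartheta(y)\le M$. In the same way $x$ is not a clockwise fold. Suppose that $x$ is a counterclockwise fold or that $y$ is a clockwise fold, and pass to the nearby chord at level $c-\epsilon$. At an endpoint which is a fold, $\phi_\pm$ increases by an amount much larger than $\epsilon$. At any other endpoint it changes by $O(\epsilon)$. So $\alpha$ increases, which is impossible.

Thus neither point is a fold. Near $x$ and $y$ the surface consists of graphs $\psi=\psi_1(z)$ and $\psi=\psi_2(z)$, and the two points over each nearby $z$ form a chord. This includes the case $z(x)=0$. By \ref{L:chords}(i), $\psi_1+\psi_2$ has a local maximum. Since $\psi_1$ and $\text{const}-\psi_2$ solve the same minimal graph equation, $\psi_1+\psi_2$ is constant.

\emph{Case 2: $x=y$ is a fold.} Normalize $\psi(x)=0$. By \ref{L:slices}(i), $S$ is locally a graph $\rho=\varrho(\theta,\psi)$, and $\varrho_\psi=0$ at $x$. By \eqref{E:fold} one of $\phi_\pm$ is given near $x$ by $M+\pi/2+k\psi$ and the other by $M-\pi/2+k\psi$. For either direction of the slice, \ref{L:chords}(ii) then gives $\varrho_\psi>0$ where $\psi>0$.

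A chord near $x$ with endpoints at $\psi=s$ and $\psi=s'$ has $\alpha=M+k(s+s')/2$. If $\varrho(\theta,-s)>\varrho(\theta,s)$ for some small $s>0$, there is such a chord with $-s<s'<s$, and so $\alpha>M$. Hence $\varrho(\theta,-s)\le\varrho(\theta,s)$ for small $s\ge0$. By the Hopf boundary lemma at $x$, equality holds.

\emph{Case 3: $x=y$ is a vertex.} Normalize $\psi$ so that $\theta=\theta_0+b\rho^k\cos k\psi+O(\rho^{k+1})$ with $b>0$. The function $D:=\theta(\rho,\psi)-\theta(\rho,-\psi)$ solves a linear elliptic equation. If $D\not\equiv0$, its leading term is a nonzero multiple of $\rho^{jk}\sin jk\psi$ with $j\geq2$. Choose $s\in(0,\pi/k)$ at which this term is positive. For small $\rho$ there is a chord with endpoints $(\rho,-s)$ and $(\rho,s')$, where $s'$ is close to $s$. Since $\theta$ is decreasing in $\psi$ near $s$ and $D(\rho,s)>0$, we have $s'>s$. Then $\alpha=M+k(s'-s)/2>M$, which is impossible. So $D\equiv0$.

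We now normalize the reflection to be $w\mapsto\overline w$, and write $\overline x$ for the image of $x$. It preserves every slice and reverses one of them, hence all of them. The function $\alpha(x,y)+\alpha(\overline y,\overline x)$ is continuous and congruent to $\pi$ modulo $2\pi$. So it is constant, and equal to $2M$. By \ref{L:chords}(ii) applied at a fold and at its image, $\vartheta=M\equiv\pi/2\pmod\pi$ at every fold. Therefore $\zeta$ is real at every fold.

Finally, each slice contains exactly one fixed point of the reflection, and this is its only point with $\zeta$ real. Hence $\{\Im\zeta\ge0\}$ is a disc in $\widehat S$ whose interior contains exactly one of $q_\pm$ and no folds. This disc is the homeomorphic image of $P$.
\end{proof}

\section{Minimal polygons in a wedge}\label{S:poly}

\subsection*{Definition and basic properties}

\begin{definition}[Polygons]\label{D:poly}
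Let $m\geq2$ and $0<\beta\le\pi/2$, and let $W_\beta\supset C$ be the closed wedge $\{0\le\psi\le\beta\}$. An \emph{$(m,\beta)$-polygon} is a compact minimally immersed disc $P$ in $W_\beta$, with interior in the interior of $W_\beta$, which satisfies the following.
\\(i) $\partial P$ consists of $2m$ \emph{vertices} on $C$ and $2m$ open arcs, the \emph{sides}, along which $P$ meets the open faces orthogonally. A side is \emph{lower} if $\psi=0$ on it and \emph{upper} if $\psi=\beta$.
\\(ii) Near each vertex $P$ is a $C^1$ graph $\theta=\theta(w)$ over a sector $\{0\le\psi\le\beta,\ \rho<\delta\}$.
\\(iii) $J>0$ in the interior, for one choice of $\nu$.
\\(iv) $z$ has exactly one zero in the interior, which we call the \emph{pole}.
\end{definition}

The disc in \ref{T:mirror} is an $(m,\pi/k)$-polygon. Lower and upper sides alternate, by (ii), and $D\theta=0$ at a vertex, by (i).

In the coordinates $(\log\rho,\psi)$ the graph in (ii) solves a Neumann problem on a half-strip. The equation has no zeroth order term, and its coefficients differ from those of the Laplacian by $O(\rho^2+|D\theta|^2)$. By the standard theory on cylindrical ends \cite{LM},
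\begin{equation}\label{E:vertex}
\theta=\text{const}+O(\rho^\gamma)\qquad\text{for every }\gamma<\pi/\beta,
\end{equation}
and the same bound holds for derivatives in these coordinates. When $\beta=\pi/2$ the graph is smooth by reflection. In all cases, therefore, $A$ is bounded, and the vertices contribute nothing to our integrations by parts.

In a conformal parametrization by the closed disc, with coordinate $s$, we have $|\nabla^jX|=O(|s-p|^{\beta/\pi-j})$ at a vertex $p$, for $j=1,2$. The Hopf differential is real along the sides and has at most simple poles at the vertices. It is not zero, since a totally geodesic disc satisfying (i) and (ii) has $J\equiv0$. So there are finitely many umbilics.

Let $h$ be either $z$ or $\nu_z$. Then $\partial_\eta h=0$ on the sides. By \eqref{E:basic} the form $*\Im(\overline h\,dh)$ is closed, and it vanishes along $\partial P$. Choosing the sign suitably, we obtain a function $F_h$ with
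\begin{equation}\label{E:flux}
dF_h=\pm|h|^2*d\arg h,\qquad \Delta F_h=-2|\Jac h|,\qquad F_h=0\ \text{ on }\partial P .
\end{equation}
Thus $F_h>0$ in the interior and $\partial_\eta F_h<0$ on the sides. Consequently $h\neq0$ on $\partial P$, and along $\partial P$ the function $\theta$ increases strictly while $\arg\nu_z$ decreases strictly. This does not use \ref{D:poly}(iv), which is therefore equivalent to $z|_{\partial P}$ having winding number one.

\begin{lemma}[The shape of a polygon]\label{L:shape}
The following hold, with $c$ depending only on $m$.
\\(i) $z$ maps $P$ homeomorphically onto a domain $\Omega$ which is star-shaped about $0$. Moreover $\nu\cdot\partial_r>0$ on the lower sides and $\nu\cdot\partial_r<0$ on the upper sides.
\\(ii) Each side is an arc of a closed convex curve in a great sphere, and $\rho$ is a concave function of arclength on it.
\\(iii) $\nu_z$ has $m-1$ zeros, counted with multiplicity.
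\\(iv) $|P|+\int_P|A|^2\le c$, and $|P\cap\{r<R\}|\le c(R^2+\beta R)$ for $R\le1/4$.
\end{lemma}

\begin{proof}
The map $z$ is a local diffeomorphism in the interior, and it takes $\partial P$ to a star-shaped Jordan curve. So it is a homeomorphism, and $P$ is a graph $\psi=\psi(z)$ with upward normal $\nu$. This normal points out of $\Omega$ on the lower sides and into $\Omega$ on the upper sides, which proves (i).

Along a side with unit tangent $\tau$ we have $\nu'=-\kappa\tau$, where $\kappa\nu$ is the curvature vector of the side. Since $\arg\nu_z$ has negative derivative, $\kappa\neq0$. At a point of the side where $r$ is least, which we call a \emph{tip}, $\nu$ is parallel to $\partial_r$, and the same inequality gives $\kappa\nu\cdot\partial_r>0$. By (i) this holds along the whole side, so $\rho''=-\rho+\kappa\,\nu_w\cdot e^{i\psi}<0$. The side and its mirror image across $C$ form a simple closed $C^1$ curve with curvature of one sign. This proves (ii).

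By (i), $\nu_z/z$ moves from $i$ to $-i$ through the right half-plane along a lower side. It returns through the left half-plane along an upper side. So $\nu_z$ has winding number $1-m$, and (iii) follows because $\Jac\nu_z\le0$.

For (iv) let $n:=J/\rho$. We have $\operatorname{div}(\rho^2\nabla\psi)=0$, $\rho^2|\nabla\psi|^2=1-n^2$ and $|\rho^2\nabla\psi\cdot\nabla r|\le J$. Testing with $\chi(r)\psi$, where $\chi\ge0$, and using $n^2\le J/\rho$, we obtain
$$\int_P\chi\le\int_\Omega\frac{\chi}{\rho}+\beta\int_\Omega|\chi'|+\beta\int_{\partial P}\chi .$$
We take $\chi=1$ or a cutoff function, and bound lengths using (ii). The bound on $\int|A|^2$ then follows from the Gauss--Bonnet theorem, since the sides are geodesics of $P$.
\end{proof}

\subsection*{The spectrum of the Laplacian}

By \ref{D:poly}(iii) the first Dirichlet eigenvalue of $L$ is zero. Hence the first Dirichlet eigenvalue of $-\Delta$ is greater than $2$. Let $\mathcal H$ be the space of $H^1$ maps $P\to\C$ with values in $\R$ on the lower sides and in $e^{i\beta}\R$ on the upper sides.

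\begin{lemma}[First eigenfunctions]\label{L:first}
(i) If $u\in H^1(P)$ and $\int u=0$, then $\int|\nabla u|^2\ge2\int u^2$, with equality only if $u=a\cdot z$ for some $a\in\C$.
\\(ii) If $\omega\in\mathcal H$, then $\int|\nabla\omega|^2\ge2\int|\omega|^2$. When $\beta<\pi/2$, equality holds only if $\omega\in\R w$.
\end{lemma}

\begin{proof}
Let $u_0$ solve $\Delta u_0+2u_0=0$ with $u_0=r$ on $\partial P$. We have $\Delta r+2r=r|\nabla\theta|^2$ and $\partial_\eta r=0$. So $u_0>r$ in the interior, and $\mu:=-\partial_\eta u_0/u_0$ is positive and bounded on the sides. Consider the Steklov problem
$$\Delta u+2u=0,\qquad\partial_\eta u=\sigma\mu u .$$
Its first eigenfunction is $u_0$, and the functions $a\cdot z$ are eigenfunctions with $\sigma=0$.

Let $u_1$ be any eigenfunction for the second eigenvalue. By Courant's theorem it has two nodal domains. Since $P$ is a disc, $u_1\geq0$ on some arc of $\partial P$ and $u_1\le0$ on the complementary arc. On $\partial P$ we have $a\cdot z+bu_0=r(a\cdot e^{i\theta}+b)$, and we can choose $a$ and $b$ so that this function is positive on the first arc and negative on the second. As $u_1$ is orthogonal to $u_0$, it is not orthogonal to $a\cdot z$. Therefore the second eigenvalue is $0$, and its eigenspace consists of the functions $a\cdot z$. The form $\int|\nabla u|^2-2u^2$ is positive definite on $H^1_0$, so on $H^1$ it has index one and this same kernel. This proves (i).

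For (ii) let $\Phi:\C\to\C$ preserve the modulus and act on the argument by the $\pi$-periodic map which is the identity on $[0,\beta]$ and decreases linearly from $\beta$ to $0$ on $[\beta,\pi]$. Then $\Phi$ is $1$-Lipschitz and preserves $\mathcal H$. If $\omega$ is a first eigenfunction in $\mathcal H$, then so is $\Phi(\omega)$, and $\int\Phi(\omega)\cdot w>0$. Since $w$ is an eigenfunction with eigenvalue $2$, the first eigenvalue is $2$.

Let now $\beta<\pi/2$, so that $\Phi$ strictly contracts angles outside the double sector $V:=\{\arg\in[0,\beta]+\pi\mathbb Z\}$. If a first eigenfunction took a value outside $V$, its argument would be locally constant there. By analyticity it would take values in a line transversal to both $\R$ and $e^{i\beta}\R$. It would then vanish on $\partial P$, which is impossible. Hence $w+t\omega$ takes values in $V$ for all $t\in\R$, which forces $\omega$ to be pointwise parallel to $w$. Choose $t$ so that $w+t\omega$ vanishes at an interior point. Then $e^{i\beta/2}\cdot\Phi(w+t\omega)$ is a nonnegative solution of $\Delta u+2u=0$ with an interior zero, and so $w+t\omega\equiv0$.
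\end{proof}

\subsection*{Jacobi fields}

Let $Q(u):=\int_P|\nabla u|^2-(|A|^2+2)u^2$.

\begin{lemma}[A lower bound for the index]\label{L:index}
$Q$ is negative definite on a space $\mathcal V$ of Lipschitz functions of dimension $2m-1$.
\end{lemma}

\begin{proof}
Write $\nu_z=Re^{i\Theta}$ and $F:=F_{\nu_z}$. Since $d\nu_z=-dz\circ A$, the map $\nu_z$ is a local diffeomorphism in the interior except at the umbilics, where it is branched. By \eqref{E:flux} the gradient lines of $F$ are the level curves of $\Theta$. The critical points of $F$ are of two kinds.

The first kind are the zeros $x_1,\dots,x_N$ of $\nu_z$, of multiplicities $d_1,\dots,d_N$. They are strict local maxima of $F$, and the descending lines which leave $x_j$ are parametrized by $\Theta\in\R/2\pi d_j\mathbb Z$. The second kind are the remaining umbilics. One of order $b$ is a saddle with $b+1$ incoming and $b+1$ outgoing lines. We have $\sum d_j=m-1$ by \ref{L:shape}(iii), and $\sum b=N-1$ by the Poincar\'e--Hopf theorem.

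For each $j$ choose a real trigonometric polynomial $\phi_j$ in $\Theta/d_j$ of degree at most $d_j$. Extend the $\phi_j$ to a function $\phi$ which is constant along the descending lines. We treat the saddles in decreasing order of $F$. At each of them we impose the $b$ linear conditions that the incoming values agree, and we assign the common value to the outgoing lines. The dimension of the space of choices is at least
$$\sum(2d_j+1)-(N-1)=2m-1 .$$
The function $\phi$ is continuous away from the $x_j$, and $u:=R\phi$ is Lipschitz.

We have $\Delta R+|A|^2R=R|\nabla\Theta|^2$ and $\partial_\eta R=0$, and $R^2|\nabla\Theta|^2$ times the area element is $|dF\wedge d\Theta|$. All but finitely many of the lines leaving $x_j$ run to $\partial P$, where $F=0$. Hence
$$\int_P|\nabla u|^2-|A|^2u^2=\int_PR^2\big(|\nabla\phi|^2-|\nabla\Theta|^2\phi^2\big)=\sum_jF(x_j)\int_0^{2\pi d_j}(\phi_j'^2-\phi_j^2)\,d\Theta\le0 ,$$
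and so $Q(u)\le-2\int u^2$.
\end{proof}

\begin{lemma}[Nondegeneracy]\label{L:nondeg}
If $(m,\beta)\neq(2,\pi/2)$, then the Neumann kernel $\mathcal K$ of $L$ on $P$ is spanned by $\nu\cdot\partial_\theta$.
\end{lemma}

\begin{proof}
Let $Y=(Y_z,Y_w)$ be a bounded $H^1$ field along $P$ with $Y\cdot X=0$ and $Y_w\in\mathcal H$. Suppose that the variation of the metric induced by $Y$ is pure trace. Then the second variations of energy and area agree \cite{EM}:
\begin{equation}\label{E:EM}
\int_P|\nabla Y|^2-2|Y|^2=Q(Y\cdot\nu).
\end{equation}
Indeed, for any smooth $Y$ vanishing near the vertices, the two sides differ by a constant times the squared $L^2$ norm of the trace-free variation of the metric. There are no boundary terms, because the faces are totally geodesic. That identity extends to our fields by density in $H^1$.

Parametrize $P$ conformally by the disc, and consider $Y=u\nu+dX(V)$ with $u\in\mathcal V\oplus\mathcal K$ and $V$ tangent to the unit circle. The pure trace condition is an equation $\overline\partial V=\mu_u$, where $\mu_u$ is bounded and linear in $u$. With this boundary condition $\overline\partial$ is surjective and has a kernel of dimension three, and the solutions lie in $W^{1,p}$ for every $p<\infty$. So the pairs $(u,V)$ form a space of dimension $2m+2+\dim\mathcal K$.

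We impose the $2m$ conditions that $V$ vanish at the vertices. These give $V=O(|s-p|^{1-\epsilon})$ at each vertex $p$, and so $Y\in H^1\cap L^\infty$. We also impose the two conditions $\int Y_z=0$. There remains a space of fields $Y$ of dimension at least $\dim\mathcal K$. On it the right side of \eqref{E:EM} is nonpositive, and by \ref{L:first} the left side is nonnegative. Hence $Y=(Bz,\omega)$, where $B$ is a real linear map, $\omega$ is a first eigenfunction in $\mathcal H$ or zero, and
$$z\cdot Bz+w\cdot\omega=0 .$$

If $\beta<\pi/2$, then $\omega=bw$, and $z\cdot Bz+b(1-|z|^2)=0$ on $\Omega$. So $b=0$ and $B$ is skew. If $\beta=\pi/2$, then $z\cdot Bz$ vanishes at $2m\geq6$ points of the unit circle, so again $B$ is skew. Then $w\cdot\omega=0$, so $\omega$ vanishes on $\partial P$ and hence everywhere. In both cases $Y\in\R\partial_\theta$, and so $\dim\mathcal K\le1$. Finally, $\nu\cdot\partial_\theta$ belongs to $\mathcal K$ and is nonzero at the vertices.
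\end{proof}

\section{Varying the angle}\label{S:angle}

\subsection*{Openness}

We identify wedges of different angles by rescaling $\psi$. Given a polygon $P$, fix a vector field which is transversal to $P$, invariant under reflection in the faces, and equal to $\pm\partial_\theta$ near the vertices. We describe nearby surfaces as graphs along its flow. The graphing functions lie in the space $\mathcal X$ of $C^{2,1/2}_{loc}$ functions which satisfy the Neumann condition and, near each vertex, are a constant plus $\rho^{3/2}$ times a function bounded in $C^{2,1/2}$ in the coordinates $(\log\rho,\psi)$. Closeness and convergence of polygons refer to $\mathcal X$.

\begin{lemma}[Openness]\label{L:open}
Let $P$ be an $(m,\beta)$-polygon with $(m,\beta)\neq(2,\pi/2)$. For $\beta'\le\pi/2$ close to $\beta$ there is an $(m,\beta')$-polygon close to $P$. It depends continuously on $\beta'$, and among the polygons close to $P$ it is unique up to rotation along $C$.
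\end{lemma}

\begin{proof}
The mean curvature $H$ depends smoothly on $\beta'$ and on the graphing function, with values in $\rho^{-1/2}C^{0,1/2}$. The indicial roots at the vertices are the integer multiples of $\pi/\beta\geq2$, so the linearization is Fredholm of index zero \cite{LM}. By \ref{L:nondeg} its kernel is generated by the rotations along $C$, and its range is the orthogonal complement of $J':=\nu\cdot\partial_\theta$. The implicit function theorem gives graphs, unique up to rotation, with $H=\lambda J'$ for a constant $\lambda$. Since $\partial_\theta$ is a Killing field tangent to the faces, each graph satisfies $\int H\,\nu\cdot\partial_\theta=0$. Hence $\lambda=0$.

On the new surface $J$ is a Dirichlet Jacobi field close to that of $P$. The Dirichlet eigenvalues of $L$ vary continuously, and on $P$ the eigenvalue $0$ is the first one and is simple. So $J$ remains a first eigenfunction, and \ref{D:poly}(iii) holds. The winding number of $z$ does not change, so \ref{D:poly}(iv) holds.
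\end{proof}

\subsection*{Blow-ups}

We will take smooth pointed limits $\Sigma$ of rescaled polygons with $m$ fixed and with uniformly bounded curvature. The limit ambient space will be $\R^3$, a half-space, or the slab $\{0\le x_3\le1\}$, and $\partial_\psi$ becomes vertical. Such a limit is complete, meets the boundary planes orthogonally, and has $\nu_3\ge0$. It has finite total curvature by \ref{L:shape}(iv). It is simply connected, because a short simple loop in a polygon bounds a disc which stays near the loop by the maximum principle.

If $\Sigma$ has no boundary, it is flat by Osserman's theorem. Otherwise we reflect it and apply the structure theory for finite total curvature \cite{Osserman,MeR}. We find that $\Sigma$ is conformally the closed disc minus finitely many boundary points, that its Weierstrass data are meromorphic at these punctures, and that its Gauss map $G$ is constant or a finite Blaschke product. If $\Sigma$ is not flat, its boundary curves are strictly convex. The lower ones bend towards $\nu$ and the upper ones towards $-\nu$.

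By \ref{L:shape}(i) we also have
\begin{equation}\label{E:star}
\nu\cdot Z\ge0\ \text{ on the lower boundary},\qquad \nu\cdot Z\le0\ \text{ on the upper boundary}.
\end{equation}
Here $Z$ is the horizontal position vector measured from the limit of $\{z=0\}$, if that circle stays at bounded distance. Otherwise $Z$ is a constant horizontal unit vector.

In the slab, completeness forces $x_3$ to jump between $0$ and $1$ at each puncture $p_j$. So $\Sigma$ is given, up to a horizontal translation, by
\begin{equation}\label{E:tower}
Y_p=(x_p,y_p),\qquad x_p(s)=-\frac1\pi\sum_jv_j\log|s-p_j|,\qquad |v_j|=1,\qquad\sum_jv_j=0,
\end{equation}
where $v_j\in\C$ and $y_p$ is the harmonic measure of every other boundary arc. If there are $2m'$ punctures, then $G$ has degree $m'-1$.

\begin{lemma}[Curvature estimate]\label{L:curv}
On all $(m,\beta)$-polygons $\beta\rho|A|$ is bounded by a constant depending only on $m$.
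\end{lemma}

\begin{proof}
Otherwise we rescale by $|A|$ at points where $\beta\rho|A|$ is maximal. At most one face stays at bounded distance, so we obtain a nonflat limit in a half-space. We may take its boundary to be lower. The normal along the boundary takes all but finitely many horizontal directions, so $Z$ in \eqref{E:star} is not constant.

The positive harmonic function $x_3$ vanishes on the boundary, so there is a puncture, say $s=0$, at which it has a simple pole. Along the boundary near this puncture $|Z|$ is comparable to $1/|s|$, and $Z$ is asymptotically tangent to the boundary curve. Also $G'(0)\neq0$, since $G$ is a Blaschke product. Differentiating along the curve, which bends towards $\nu$, we find that $\nu\cdot Z$ tends to $-\infty$ like a multiple of $\log|s|$. This contradicts \eqref{E:star}.
\end{proof}

\subsection*{Compactness}

\begin{lemma}[Positive limiting angle]\label{L:compact}
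Let $P_i$ be $(m,\beta_i)$-polygons with $\beta_i\to\beta\in(0,\pi/2)$. Then a subsequence converges to an $(m,\beta)$-polygon.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. Let $\delta_i\le1/2$ be the largest number such that near every vertex $P_i$ contains a graph over the sector of radius $\delta_i$ with $|D\theta|\le\epsilon$.

These graphs cover $P_i\cap\{\rho<\delta_i/2\}$. Indeed, $w\cdot e^{i\beta_i/2}$ is superharmonic and lies between $\rho\cos(\beta_i/2)$ and $\rho$. Each component of one of its sublevel sets therefore meets $\partial P_i$, and so contains a vertex by \ref{L:shape}(ii). If $\epsilon$ is small, the graphs satisfy \eqref{E:vertex} with $\gamma=7/4$, uniformly after rescaling by $1/\delta_i$.

Suppose that $\delta_i\to0$. Rescale by $1/\delta_i$ at a vertex whose graph attains slope $\epsilon$. By \ref{L:curv} and the preceding paragraph we obtain a complete minimal surface $\Sigma$ in a Euclidean wedge of angle $\beta$. It has finite total curvature and at most $2m$ vertices, and it attains slope $\epsilon$. Following its boundary from the base vertex, we reach an unbounded side which begins at a vertex. On this side $\rho$ is concave and nonnegative, and $\rho'=1$ initially.

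Let $y_j\to\infty$ along this side, and rescale $\Sigma$ by $1/\rho(y_j)$ at $y_j$. Since the total curvature is finite, the limit is flat away from the edge. It contains the segment through the base point normal to the face. Because $\beta<\pi/2$, this segment reaches the other face, and the limit is orthogonal to that face too. So the limit is orthogonal to the edge, and $\rho'(y_j)\to1$. By concavity $\rho'\equiv1$, and the side is a ray orthogonal to the edge. By uniqueness for the Cauchy problem $\Sigma$ is a flat sector orthogonal to the edge, which is a contradiction.

Hence $\inf\delta_i>0$. Outside the graphs the curvature and the area are bounded. So a subsequence converges in $\mathcal X$ to a minimal disc which satisfies \ref{D:poly}(i,ii) and $J\geq0$. If $J\equiv0$, the graphs at the vertices are independent of $\psi$, hence constant. The disc then covers a lune and has only two vertices, contrary to $m\ge2$. So $J>0$ in the interior. By \eqref{E:flux} the function $z$ has no zeros on the boundary, and its winding number is still one.
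\end{proof}

\begin{definition}[Towers]\label{D:tower}
The map $Y_p$ of \eqref{E:tower}, with $2m$ punctures, is a \emph{tower} if it is conformal and each $v_{j+1}$ is obtained from $v_j$ by a rotation through an angle in $[0,\pi)$, these angles having sum $2\pi$.
\end{definition}

\begin{lemma}[Zero limiting angle]\label{L:zero}
Let $P_i$ be $(m,\beta_i)$-polygons with $\beta_i\to0$. Then along a subsequence there are conformal parametrizations $X_i$ by the disc, with vertices $p^i\to p$, such that $\beta_i^{-1}(z,\psi)\circ X_i$ converges to a horizontal translate of a tower $Y_p$ with $2m$ punctures. The convergence is smooth away from the punctures.
\end{lemma}

\begin{proof}
We claim that $r\le c\beta_i$ at the tips. Otherwise we rescale by $1/(\beta_i\rho)$ at offending tips. We obtain a limit \eqref{E:tower} for which $Z$ is constant and $\nu=\pm Z$ at the base point. This limit is not flat, by \eqref{E:star}. Also by \eqref{E:star}, $\nu\perp Z$ at the punctures, so $v_j=\pm Z$. Each boundary curve is the graph of a convex function in the direction $Z$, and so cannot go to infinity in the direction $-Z$. Thus $v_j=Z$ for all $j$, contrary to $\sum v_j=0$.

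Now rescale by $1/\beta_i$ at the pole. By \ref{L:shape}(i) each tip is joined to the pole within $P_i\cap\{r\le c\beta_i\}$. By \ref{L:shape}(iv) and \ref{L:curv} the rescaled intrinsic distances from the pole to the tips are therefore bounded. So the limit \eqref{E:tower} has a boundary curve for each of the $2m$ sides. It has no others, because $\deg G\le m-1$ by \ref{L:shape}(iii).

Each boundary curve is complete, strictly convex and, by \ref{L:shape}(ii), embedded. So it turns through an angle in $(0,\pi]$, and these angles have sum $2\pi\deg G=2\pi(m-1)$. Their supplements are the angles between consecutive $v_j$, and so the limit is a tower.

Finally, remove from $P_i$ a region approximating a large compact part of the tower. What remains is $2m$ discs, each containing one vertex and attached at the far end of a long and nearly flat strip. Hence the conformal structures converge, and so do the normalized parametrizations.
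\end{proof}

\section{Thin wedges}\label{S:thin}

\subsection*{An extremal property of towers}

Let $\mathcal T$ be the space of cyclically ordered $2m$-tuples on the circle modulo M\"obius transformations. It is a cell of dimension $2m-3$, and we represent it by fixing three of the points. Given a tower $Y_p$, we set $\epsilon_j:=(-1)^j$ and
$$c_{jl}:=v_j\cdot v_l-\epsilon_j\epsilon_l,\qquad\Dcal(q):=\sum_{j<l}c_{jl}\log|q_j-q_l| .$$
Since $c_{jj}=0$ and $\sum_lc_{jl}=0$, the function $\Dcal$ is well defined on $\mathcal T$. We write $Y_q$ for the map \eqref{E:tower} with the same $v_j$ and with punctures $q$.

\begin{lemma}[Towers maximize $\Dcal$]\label{L:max}
$\Dcal$ attains its maximum on $\mathcal T$ at $p$ and nowhere else, and its Hessian at $p$ is negative definite.
\end{lemma}

\begin{proof}
We work in the upper half-plane. Let $\Pi(s):=\prod(s-q_j)$, and define polynomials $B$ and $W$ by
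$$\frac B\Pi=\sum\frac{v_j}{s-q_j},\qquad \frac W\Pi=\sum\frac{\epsilon_j}{s-q_j}.$$
We write $B^*(s):=\overline{B(\overline s)}$. By the Hopf lemma applied to $y_q$, the polynomial $W$ has degree $2m-2$ and no real zeros. The function $(BB^*-W^2)/\Pi^2$ has only simple poles, with residues $2\,\partial\Dcal/\partial q_j$. So $q$ is critical if and only if $BB^*=W^2$, that is, if and only if $Y_q$ is conformal. In particular $p$ is critical.

For a unit vector $e$ the nonzero numbers $e\cdot v_j$ change sign exactly twice in cyclic order. The form $\sum(e\cdot v_j)\,ds/(s-q_j)$ has two fewer zeros than poles, and it has a zero between any two consecutive poles with residues of the same sign. So all its zeros are on the boundary. Since $e$ is arbitrary, $x_q$ is a local diffeomorphism and $|B|\neq|B^*|$ in the open half-plane.

\emph{The Hessian at a critical point $q$.} Conjugating the $v_j$ if necessary, we may assume that $B$ has no zeros in the upper half-plane. Then $B=E^2$ and $W=\pm EE^*$, where $E$ has degree $m-1$ and all its zeros lie in the lower half-plane. By the Hermite--Biehler theorem, for real $s$ and $t$,
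$$K(s,t):=\frac{\Im\big(E(s)\overline{E(t)}\big)}{s-t}=\pm\sum_ae_a(s)e_a(t),$$
where $\{e_a\}$ is a basis of the real polynomials of degree at most $m-2$. Write $\Pi_j:=\Pi'(q_j)$. Taking residues gives $v_j=E(q_j)^2/\Pi_j$ and $\epsilon_j=\pm|E(q_j)|^2/\Pi_j$, and so
$$\frac{c_{jl}}{(q_j-q_l)^2}=-\frac{2K(q_j,q_l)^2}{\Pi_j\Pi_l}.$$
Recall that $\sum_lf(q_l)/\Pi_l=0$ for every polynomial $f$ of degree at most $2m-2$. The Hessian in the direction $(t_j)$ is therefore
$$\sum_{j,l}\frac{K(q_j,q_l)^2(t_j-t_l)^2}{\Pi_j\Pi_l}
=-2\sum_{j,l}\frac{K(q_j,q_l)^2t_jt_l}{\Pi_j\Pi_l}
=-2\sum_{a,b}\Big(\sum_j\frac{t_je_a(q_j)e_b(q_j)}{\Pi_j}\Big)^2 .$$
The products $e_ae_b$ span a space of dimension $2m-3$. So the kernel has dimension three and consists of the M\"obius directions. Thus every critical point is a nondegenerate local maximum on $\mathcal T$.

\emph{Properness.} The harmonic conjugate $\xi$ of $x_p$ takes a constant value $\xi_a$ on the $a$-th boundary arc, where $y_p$ takes the value $y_a\in\{0,1\}$. The $\xi_a$ are the consecutive vertices of a convex polygon with unit sides, some of which may be collinear. Since $\xi$ is a local diffeomorphism, it maps the open half-plane diffeomorphically onto the interior of this polygon. By conformality $|\nabla(y_p\circ\xi^{-1})|<1$. It follows that
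$$N_{ab}:=|\xi_a-\xi_b|^2-(y_a-y_b)^2>0$$
for nonadjacent arcs. (If the segment from $\xi_a$ to $\xi_b$ lies in the boundary of the polygon, its length is at least $2$.) This is the condition of Jenkins and Serrin \cite{JS}. Summing by parts, we obtain
$$\Dcal(q)=-\frac14\sum_{a,b\text{ nonadjacent}}N_{ab}\log\frac{|q_a-q_b|\,|q_{a+1}-q_{b+1}|}{|q_{a+1}-q_b|\,|q_a-q_{b+1}|}.$$
Each logarithm is positive, and the largest one tends to infinity as $q$ leaves every compact subset of $\mathcal T$. So $\Dcal\to-\infty$.

The basins of attraction of the critical points under the gradient flow are now open and disjoint, and they cover the connected space $\mathcal T$. Hence there is only one critical point.
\end{proof}

\subsection*{Uniqueness for small angles}

For $a\in\C$ with $|a|<1$, let $\gamma_a$ be the conformal dilation of $\Sph^3$ with conformal factor $\sqrt{1-|a|^2}/(1+a\cdot z)$. It preserves $\psi$. Integrating $\Delta\log(1+a\cdot z)$ over a polygon $P$ gives the identity (compare \cite{LY,MR})
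\begin{equation}\label{E:mob}
\Ecal(\gamma_a\circ X)=|P|-\int_P\frac{(a\cdot\nu_z)^2}{(1+a\cdot z)^2}.
\end{equation}

\begin{lemma}[Small angles]\label{L:small}
For each $m\geq2$ and all sufficiently small $\beta$, any two $(m,\beta)$-polygons differ by a rotation along $C$.
\end{lemma}

\begin{proof}
Otherwise there are inequivalent pairs $P_i$, $P_i'$ with $\beta_i\to0$. We number the vertices of both starting from a lower side, and apply \ref{L:zero} to both sequences. Let $Y_p$ be the limit of the $P_i$, and let $p'\in\mathcal T$ be the limit of the conformal classes of the $P'_i$. Fix a closed ball $\mathcal B\subset\mathcal T$ with $p$ and $p'$ in its interior. We construct test maps on $P_i'$ from $P_i$.

\emph{Step 1: deformations of the tower.} Near $q_j$, in a logarithmic coordinate, $Y_q$ is exponentially close to a conformal parametrization of a vertical half-strip in the direction $v_j$. By Green's formula, the energy of $Y_q$ outside the discs $|s-q_j|<\delta$ is
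$$\frac{2m}\pi\log\frac1\delta-\frac1\pi\sum_{j<l}(v_j\cdot v_l+\epsilon_j\epsilon_l)\log|q_j-q_l|+o(1).$$
We have $v_j\cdot x_q=T$ at the radius $\delta_j$ given by $\log(1/\delta_j)=\pi T+\sum_{l\neq j}v_j\cdot v_l\log|q_j-q_l|+o(1)$. So the energy of $Y_q$, truncated at $v_j\cdot x_q=T$ in each end, is
$$2mT+\Dcal(q)/\pi+o(1).$$

Choose M\"obius transformations $\sigma_j$ of the disc which take $q_j$ to $p_j$, depend smoothly on $q$, and are the identity when $q=p$. We choose their derivatives at $q_j$ so that $Y_q-Y_p\circ\sigma_j$ tends there to a horizontal vector orthogonal to $v_j$. Define $\widetilde Y_q$ by interpolating smoothly from $Y_q$ to $Y_p\circ\sigma_j$ between the distances $T$ and $2T$ along the $j$-th end. This costs energy $O(1/T)$. Near the punctures $\widetilde Y_q$ is a conformal reparametrization of $Y_p$, so the difference $e_T(q)$ of their energies is well defined. As $T\to\infty$,
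$$e_T\to(\Dcal-\Dcal(p))/\pi\qquad\text{in }C^2(\mathcal B).$$
By \ref{L:max} we can fix $T$ so that $e_T<0$ on $\mathcal B\setminus\{p\}$ and $e_T$ has a nondegenerate maximum at $p$, with value $0$.

\emph{Step 2: deformations of $P_i$.} Choose diffeomorphisms $\tau_q$ of the disc, smooth in $q$, with $\tau_p$ the identity and $\tau_q=\sigma_j$ near $q_j$. Then $\varphi_q:=\widetilde Y_q-Y_p\circ\tau_q$ vanishes near the punctures, and its vertical component vanishes on the boundary. Define a map $X_{i,q}$ into $\Sph^3$ by
$$(z,\psi)\circ X_{i,q}:=(z,\psi)\circ X_i\circ\tau_q+\beta_i\varphi_q .$$
It satisfies the boundary conditions of a polygon with vertices $\tau_q^{-1}(p^i)$. As $i\to\infty$ these vertices converge to $q$ in $C^1(\mathcal B)$. So there are $q^i\to p'$ for which they represent the conformal class of $P_i'$.

The functions $\beta_i^{-2}(\Ecal(X_{i,q})-|P_i|)$ converge to $e_T$ in $C^2(\mathcal B)$. They vanish to first order at $p$, because $X_i$ is conformal and harmonic. Hence for large $i$
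$$\Ecal(X_{i,q})\le|P_i|-c\beta_i^2|q-p|^2 ,$$
where here and below $c$ and $c'$ are positive and independent of $i$, $q$ and $a$.

Up to conformal reparametrization, $X_{i,q}$ differs from $X_i$ only in a region where $z=O(\beta_i)$. In that region the squared conformal factor of $\gamma_a$ is $(1-|a|^2)(1+O(\beta_i|a|))$. Since the tower is not flat, the integral in \eqref{E:mob} is at least $c\beta_i^2|a|^2$. Therefore
\begin{equation}\label{E:compare}
\Ecal(\gamma_a\circ X_{i,q})\le|P_i|-c\beta_i^2|a|^2-(1-|a|^2)\beta_i^2\big(c|q-p|^2-c'\beta_i|a||q-p|\big).
\end{equation}
For large $i$ the right side is at most $|P_i|$, with equality only if $a=0$ and $q=p$.

\emph{Step 3: comparison.} Regard $X_{i,q^i}$ as a map on $P_i'$. By Hersch's degree argument there is $a$ such that the $z$-component of $\gamma_a\circ X_{i,q^i}$ has mean zero on $P'_i$. Its $w$-component lies in $\mathcal H$, and it has unit length. By \ref{L:first} on $P'_i$ and by \eqref{E:compare},
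$$|P_i'|\le\Ecal(\gamma_a\circ X_{i,q^i})\le|P_i| .$$
Exchanging the roles of the two sequences, we see that equality holds. So $a=0$ and $q^i=p$. The equality cases of \ref{L:first} give $X_i=(Bz',bw')$, where $(z',w')$ is the position vector of $P_i'$. The identity $|Bz'|^2+b^2(1-|z'|^2)=1$ holds on an open set of values of $z'$, so $B$ is orthogonal and $b^2=1$. Both polygons lie in the same wedge and their $z$-projections preserve orientation. Hence $b=1$ and $B$ is a rotation, which is a contradiction.
\end{proof}

\section{The main Theorems}

\begin{lemma}[Uniqueness of polygons]\label{L:unique}
If $(m,\beta_0)\neq(2,\pi/2)$, then any two $(m,\beta_0)$-polygons differ by a rotation along $C$.
\end{lemma}

\begin{proof}
Suppose not, and let $\beta_*$ be the infimum of the angles $\beta\le\beta_0$ for which there are two inequivalent $(m,\beta)$-polygons. By \ref{L:small} and \ref{L:open} we have $0<\beta_*<\beta_0$. By \ref{L:compact} there is a sequence of inequivalent pairs which converges to a pair of $(m,\beta_*)$-polygons. These are inequivalent, by the local uniqueness in \ref{L:open}. Applying \ref{L:open} once more, we obtain inequivalent polygons at angles below $\beta_*$, which is a contradiction.
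\end{proof}

\begin{theorem}\label{T:rot}
Let $m,k\geq2$, and let $S$ be a closed embedded minimal surface in $\Sph^3$ of genus $(m-1)(k-1)$. Suppose that $S$ is invariant under a rotation of order $k$ about a great circle which it meets in exactly $2m$ points. Then $S$ is congruent to $\xi_{m-1,k-1}$.
\end{theorem}

\begin{proof}
If $m=k=2$, this is Brendle's theorem \cite{Brendle}. Otherwise, by \ref{T:mirror}, $S$ is congruent to the surface generated from an $(m,\pi/k)$-polygon by reflections in the faces of the wedge. The same is true of $\xi_{m-1,k-1}$, which satisfies the hypotheses by its construction \cite{Lawson}. We conclude by \ref{L:unique}.
\end{proof}

\begin{theorem}\label{T:hyp}
Let $X:\Sigma\to\Sph^3$ be a minimal immersion of a closed orientable surface of genus $g\ge2$ with $\lambda_1=2$. If $g=2$, or more generally if the induced conformal structure is hyperelliptic, then $X$ is an embedding onto a surface congruent to $\xi_{g,1}$.
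\end{theorem}

\begin{proof}
There is a holomorphic map $\Sigma\to\Sph^2$ of degree two, so $\lambda_1|\Sigma|\le16\pi$ by Yang and Yau \cite{YY}. In the case of equality the components of such a map are first eigenfunctions. Its energy density is then constant, which is impossible at a branch point. So $|\Sigma|<8\pi$, and $X$ is an embedding by Li and Yau \cite{LY}.

Let $\iota$ be the hyperelliptic involution. By Montiel and Ros \cite{MR}, a conformal class on a closed surface of positive genus contains at most one metric which admits a minimal immersion into a unit sphere by first eigenfunctions. Hence $\iota$ is an isometry. By the Gauss equation it preserves the modulus of the Hopf differential, and so it preserves that differential up to sign. By Bonnet's theorem $X\circ\iota=\mathsf T\circ X$ for some $\mathsf T\in O(4)$.

The map $\mathsf T$ fixes $2g+2\geq6$ distinct points of $X(\Sigma)$ and acts as $-1$ on the tangent planes there. Its fixed subspace in $\R^4$ therefore has dimension exactly two. So $\mathsf T$ is the half-turn about a great circle, and this circle meets $X(\Sigma)$ in exactly the $2g+2$ fixed points of $\iota$. We apply \ref{T:rot} with $k=2$ and $m=g+1$.
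\end{proof}

\begin{corollary}[Genus two]
Yau's conjecture holds for the closed embedded minimal surfaces of genus two in $\Sph^3$ if and only if all of them are congruent to $\xi_{2,1}$.
\end{corollary}

\begin{proof}
One direction is \ref{T:hyp}. The other holds because $\lambda_1(\xi_{2,1})=2$, by Choe and Soret \cite{CS}.
\end{proof}

\begin{remark}[Earlier symmetry hypotheses]
Theorem \ref{T:rot} contains the strengthening anticipated in \cite[Remark 4.6]{KW}, where only the reflections in great spheres are assumed. By \cite[Corollary 4.4]{KW} the fundamental domain is then a quadrilateral or a pentagon. By \cite[(4.3)]{KW} a pentagon would have angle sum $(2+1/k+1/m)\pi$. This is impossible, since one of its angles is $\pi/k$ or $\pi/m$ and the others are at most $\pi/2$. In the quadrilateral case the surface meets $C$ in $2m$ points, and \ref{T:rot} applies. The theorem also implies \cite[Conjecture 1.20]{KKMS}, whose hypotheses provide a half-turn with $2g+2$ fixed points.
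\end{remark}

\begin{remark}[Counterexamples to modifications of the theorems]
The surface of genus three in \cite{KPS} is not a Lawson surface. It has $\lambda_1=2$ by \cite{CS}, and it is invariant under half-turns. So the hyperelliptic hypothesis cannot be removed from \ref{T:hyp}, and the hypothesis on the number of fixed points cannot be removed from \ref{T:rot}.
\end{remark}

\end{document}
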